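\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\eps{\varepsilon}
\def\om{\omega}
\def\Om{\Omega}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\hol}{Hol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Divisible domains admitting contracting self-maps}
\author{Claude}
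\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded domain covering a compact complex manifold is symmetric
as soon as it is star-shaped or its boundary is locally a continuous graph, and
that it is biholomorphic to the ball when its boundary is $C^1$. The proof rests
on a characterization of bounded symmetric domains by the existence of
contracting self-maps close to the identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An old problem in several complex variables is to single out the symmetric
domains among the bounded domains of $\C^n$ that cover a compact complex
manifold. We call such domains \emph{divisible}. Some hypothesis is needed: the
universal cover of a Kodaira fibration is a bounded domain with discrete
automorphism group, see~\cite{Gri71,Sha77}. Wong~\cite{Won77} and
Rosay~\cite{Ros79} proved that a divisible domain with $C^2$ boundary is
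biholomorphic to the ball, and Zimmer~\cite{Zim21a} lowered the regularity to
$C^{1,1}$. Vey~\cite{Vey70} showed that divisible Siegel domains are symmetric,
and Frankel~\cite{Fra89} obtained the same conclusion for convex domains, as
conjectured by Yau. Pu and Wang~\cite{PW26} have recently treated piecewise
$C^2$ boundaries. We refer to their paper and to~\cite{Zim21b} for quotients of
finite volume, including a result of Kuai, Liu and Wu in the convex case.

Without convexity, these results leave open how much boundary regularity is
needed to force symmetry. To our knowledge the answer was not known for
Lipschitz domains, nor even for domains of class $C^{1,\alpha}$ with $\alpha<1$.
We shall see that continuity of the boundary is enough.

\smallskip

Our starting point is dynamical. Say that a holomorphic self-map of a complex
manifold is \emph{contracting} if its iterates converge to a constant map. Every
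bounded domain has such maps. A domain that is star-shaped with respect to $0$
has some arbitrarily close to the identity, namely $z\mapsto tz$ with $0<t<1$.
This applies to any bounded symmetric domain in its Harish-Chandra realization.
Our main result is a converse.

\begin{letthm}\label{thm:A}
Let $N$ be the universal cover of a compact complex manifold with ample
canonical bundle. The following are equivalent.
\begin{enumerate}
\item $N$ is biholomorphic to a bounded symmetric domain.
\item The identity of $N$ is a locally uniform limit of contracting maps.
\item The identity of $N$ can be joined to a contracting map (for instance a
constant one) by a continuous path of holomorphic self-maps.
\end{enumerate}
\end{letthm}

A finer statement, valid for every such $N$, is given in
Theorem~\ref{thm:precise}.

\smallskip

The strategy resembles that of Favre and Ruggiero~\cite{FR14}. They proved that a
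single contracting automorphism of a normal surface singularity forces the
existence of a $\C^*$-action; see~\cite{Mor24} for higher dimensions. They first
measure the contraction with a plurisubharmonic function that decreases under
the dynamics. They then linearize the map to obtain a holomorphic flow, whose
imaginary times form a circle of symmetries.

Our proof has loosely analogous stages, although our setting is global and none of their
statements applies directly. The part of their Green function is played by the
potential of the K\"ahler--Einstein metric. It allows us to turn self-maps close
to the identity into a holomorphic vector field $Z$ whose divergence takes its
values in the left half-plane. The new step is the passage to imaginary time. We
rotate $Z$ as far as this condition allows, and use the deck group to
concentrate on points where the condition is about to fail. Since the divergence
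is an eigenfunction of the Laplacian, the maximum principle shows that the
limiting field preserves the volume, hence the metric. Thus $\aut(N)$ is not
discrete, and the splitting theorem of Nadel and Frankel~\cite{Nad90,Fra95}
takes over.

\smallskip

We now come back to domains. The boundary of a domain is said to be
\emph{continuous} if, near each boundary point and in suitable real affine
coordinates, the domain is the region lying above the graph of a continuous
function. This is the case for convex domains and for domains with Lipschitz or
H\"older boundary.

\begin{letthm}\label{thm:B}
Let $\Om\subset\C^n$ be a bounded domain on which a discrete group of
biholomorphisms acts freely with compact quotient.
\begin{enumerate}
\item If $\Om$ is star-shaped, then it is biholomorphic to a bounded symmetric
domain.
\item If $\partial\Om$ is continuous, then $\Om$ is biholomorphic to a bounded
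symmetric domain.
\item If $\partial\Om$ is of class $C^1$, then $\Om$ is biholomorphic to the
ball.
\end{enumerate}
\end{letthm}

In (b) and (c) the regularity is only needed near one peak point, for instance
near a point of $\overline\Om$ at maximal distance from the origin. Every
bounded symmetric domain is divisible and has a convex realization. Hence the
conclusions of (a) and (b) cannot be improved, and (c) fails for Lipschitz
boundaries.

Several of our tools are classical. The eigenvalue equation for the divergence
goes back to Matsushima~\cite{Mat57}, and the construction of vector fields from
maps close to the identity to H.~Cartan, see~\cite[Chapter~9]{Nar71}.
One-parameter groups were obtained by rescaling in~\cite{Fra89,BP91,Zim21a}, and
the last of these papers also relies on the splitting theorem. Choi and
Lee~\cite{CL21} construct complete vector fields from K\"ahler--Einstein
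potentials whose gradient has constant length. In contrast with the rescaling
method, we never need a sequence of rescaled domains to converge. This is why
neither convexity nor second derivatives of the boundary play any role.

\smallskip

Our proof uses the compactness of the quotient, and we do not know the answer to
the following questions. Remark~\ref{rmk:teich} contains a partial result on the
first one.

\begin{question}
Does Theorem~\ref{thm:B} hold for pseudoconvex domains having a quotient of
finite K\"ahler--Einstein volume?
\end{question}

\begin{question}
Let $\Om$ be a bounded domain with continuous boundary such that
$\Om/\aut(\Om)$ is compact. Is $\Om$ homogeneous?
\end{question}


\section{Divisible manifolds}

All manifolds are connected. We write $\hol(N)$ for the space of holomorphic
self-maps of $N$, with the topology of locally uniform convergence.

\begin{defi}
A complex manifold $N$ is \emph{divisible} if it is a Galois cover of a compact
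complex manifold with ample canonical bundle. The deck group is denoted by
$\Gamma$.
\end{defi}

When $N$ is a bounded domain, ampleness is automatic, since the Bergman kernel
induces a positively curved metric on the canonical bundle of the quotient. So
the definition agrees with that of the introduction.

By the theorem of Aubin and Yau~\cite{Aub78,Yau78a}, a divisible manifold
carries a complete $\Gamma$-invariant K\"ahler metric $\om$ with
$\operatorname{Ric}(\om)=-\om$. We shall use the following structure theorem.

\begin{thm}[Nadel~\cite{Nad90}, Frankel~\cite{Fra95}]\label{thm:NF}
A compact complex manifold with ample canonical bundle has a finite unramified
cover biholomorphic to $M_1\times M_2$, where the universal cover of $M_1$ is a
bounded symmetric domain, and the universal cover of $M_2$ has discrete
automorphism group. Either factor may be a point.
\end{thm}

Thus a simply connected divisible manifold can be written as
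\begin{equation}\label{eq:split}
N=D\times R,
\end{equation}
where $D$ is a bounded symmetric domain, $R$ is divisible, and $\aut(R)$ is
discrete. We denote by $\pi:N\to R$ the projection.

A divisible bounded domain is complete for its Kobayashi distance, because this
distance descends to a compact quotient. The same is then true of its closed
complex submanifolds, see~\cite[Chapter~3]{Kob98}. Holomorphic maps do not
increase Kobayashi distances, so Ascoli's theorem gives the next statement.

\begin{lem}\label{lem:normal}
Let $X$ be a complete Kobayashi hyperbolic manifold. Let $\psi_j:X_j\to X$ be
holomorphic maps defined on open sets $X_j\subset X$, such that every compact
subset of $X$ lies in $X_j$ for $j$ large. If $\psi_j(x)$ stays in a compact set
for some $x$, then a subsequence converges locally uniformly to an element of
$\hol(X)$.
\end{lem}


\section{Measuring contraction}\label{sec:green}

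In this section $N$ is any complex manifold of dimension $n\ge1$ endowed with a
complete K\"ahler metric $\om$ such that $\operatorname{Ric}(\om)=-\om$. We
denote by $d$ the associated distance. In local coordinates we write
$\om=i\sum g_{k\bar l}\,dz_k\wedge d\bar z_l$ and $V=\log\det(g_{k\bar l})$, so
that the Einstein equation reads $g_{k\bar l}=\partial_k\partial_{\bar l}V$. We
set $\langle Z,W\rangle=\sum g_{k\bar l}Z^k\overline{W^l}$. The operator
$\Box_\om=\sum g^{k\bar l}\partial_k\partial_{\bar l}$ is real and elliptic.

\subsection{Volume-decreasing maps and vector fields}

To a holomorphic map $\psi$ from an open subset of $N$ to $N$ we attach the
function
\begin{equation}\label{eq:u}
u_\psi:=\log\frac{\psi^*\om^n}{\om^n}=V\circ\psi-V+\log|\det D\psi|^2 .
\end{equation}
Away from the critical points of $\psi$, the Einstein equation gives
\begin{equation}\label{eq:ddcu}
\psi^*\om=\om+i\partial\bar\partial u_\psi .
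\end{equation}
The Schwarz lemma for volume forms takes the following form.

\begin{thm}[Yau~\cite{Yau78b}, Mok--Yau~\cite{MY83}]\label{thm:schwarz}
We have $u_\psi\le0$ for every $\psi\in\hol(N)$. In particular, every
automorphism of $N$ preserves $\om$.
\end{thm}

Let $Z=\sum Z^k\partial_k$ be a holomorphic vector field. By its flow $\phi_t$
we mean the local flow of $\dot z=Z(z)$ in real time. Its divergence with
respect to $\om^n$ is the complex-valued function
$$
\dv Z=\sum_k\partial_kZ^k+Z(V).
$$
It depends $\C$-linearly on $Z$, and
\begin{equation}\label{eq:flow}
u_{\phi_t}=2\int_0^t(\re\dv Z)\circ\phi_s\,ds .
\end{equation}

\begin{defi}
A holomorphic vector field $Z$ on $N$ is \emph{dissipative} if $\re\dv Z\le0$
everywhere.
\end{defi}

We do not ask the flow of a dissipative field to be defined for all positive
times.

\begin{lem}\label{lem:div}
Let $Z$ be a holomorphic vector field on $N$.
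\begin{enumerate}
\item For every vector $W$ of type $(1,0)$ we have
$\overline W(\dv Z)=\langle Z,W\rangle$.
\item We have $\Box_\om\dv Z=\dv Z$.
\item If $Z$ is dissipative and $\re\dv Z$ vanishes at one point, then
$\re\dv Z\equiv0$ and $Z$ generates a one-parameter group of automorphisms of
$N$.
\end{enumerate}
\end{lem}

\begin{proof}
As $Z$ is holomorphic, $\partial_{\bar l}\dv Z=\sum_jZ^jg_{j\bar l}$, which is
(a). The K\"ahler condition $\partial_kg_{j\bar l}=\partial_jg_{k\bar l}$ then
yields
$$
\Box_\om\dv Z=\sum_j\partial_jZ^j+\sum_{j,k,l}Z^jg^{k\bar l}\partial_jg_{k\bar l}
=\dv Z .
$$
In the situation of (c), the function $h=-\re\dv Z$ is a non-negative solution
of $\Box_\om h=h$ with a zero. It vanishes identically by the strong maximum
principle. By~\eqref{eq:flow} and~\eqref{eq:ddcu} the flow of $Z$ preserves
$\om$, and a Killing field of a complete metric is complete.
\end{proof}

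\subsection{An a priori estimate}

Fix a point $o\in N$ and a holomorphic chart centered at $o$, and let $B_r$ be
the ball of radius $r$ around $o$ for the distance $d$. Using the chart, we set
$$
\eps(\psi):=|\psi(o)|+|D\psi(o)-I|,\qquad \|Z\|:=|Z(o)|+|DZ(o)|
$$
for a map $\psi$ close to the identity and for a vector field $Z$.

\begin{prop}\label{prop:apriori}
For every $r\ge1$ there are constants $\eta,C>0$ with the following property. If
a holomorphic map $\psi:B_{r+2}\to N$ satisfies $d(\psi(x),x)\le\eta$ and
$u_\psi(x)\le0$ for all $x\in B_{r+2}$, then
$$
d(\psi(x),x)\le C\,\eps(\psi)\quad\text{for all }x\in B_r .
$$
\end{prop}

\begin{proof}
The constants below do not depend on $\psi$. By the Cauchy estimates, if $\eta$
is small then $\psi$ is as close as we wish to the identity in the $C^5$
topology on $\overline{B_{r+1}}$. In particular it has no critical point there.
Write $u=u_\psi$. By~\eqref{eq:ddcu} the forms
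$\om_s=\om+s\,i\partial\bar\partial u$, $0\le s\le1$, are K\"ahler metrics on
$B_{r+1}$ that are $C^4$-close to $\om$, and
$$
u=\log\frac{\om_1^n}{\om_0^n}=\Big(\int_0^1\Box_{\om_s}\,ds\Big)u .
$$
So $-u$ is a non-negative solution of a linear elliptic equation, whose
ellipticity and whose coefficients in $C^4$ norm are uniformly controlled.
Harnack's inequality and the Schauder estimates~\cite[Chapters~6 and~8]{GT01},
followed by~\eqref{eq:u} at the point $o$, give
$$
\|u\|_{C^3(B_r)}\le C_1|u(o)|\le C_2\,\eps(\psi).
$$
Hence $\psi^*\om-\om$ is $O(\eps(\psi))$ in $C^1(B_r)$, and the Levi-Civita
connections of these two metrics differ by $O(\eps(\psi))$ on $B_r$.

Let $c$ be a minimizing unit speed geodesic from $o$ to a point of $B_r$. The
curve $\psi\circ c$ solves the geodesic equation of $\om$ up to an error
$O(\eps(\psi))$. Its initial position and velocity differ from those of $c$ by
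$O(\eps(\psi))$. Both curves have bounded speed and stay in a fixed compact set,
so Gronwall's lemma gives the result.
\end{proof}

\begin{cor}\label{cor:compact}
A non-zero dissipative field satisfies $\|Z\|>0$. The set of dissipative fields
with $\|Z\|=1$ is compact for locally uniform convergence.
\end{cor}

\begin{proof}
Let $Z$ be dissipative. For small $t>0$, its flow $\phi_t$ satisfies the
hypotheses of the proposition by~\eqref{eq:flow}, and
$\eps(\phi_t)=t\|Z\|+o(t)$. Dividing by $t$ and letting $t\to0$, we obtain
$\sup_{B_r}|Z|\le C\|Z\|$ with $C$ independent of $Z$. We conclude by Montel's
theorem.
\end{proof}


\section{From contractions to automorphisms}

\subsection{Main statement}

The next result is the core of the paper.

\begin{thm}\label{thm:isolated}
Let $N$ be a divisible manifold such that $\aut(N)$ is discrete. Then the
identity is an isolated point of $\hol(N)$.
\end{thm}

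\subsection{Proof of Theorem~\ref{thm:isolated}}

We may assume $\dim N\ge1$. Suppose that a sequence
$\psi_j\in\hol(N)\setminus\{\id\}$ converges to the identity. We reach a
contradiction in three steps.

\medskip
\noindent{\bf Step 1.} \emph{There is a non-zero dissipative field on $N$.}

Set $\eps_j=\eps(\psi_j)$, so that $\eps_j\to0$. By Theorem~\ref{thm:schwarz}
and Proposition~\ref{prop:apriori}, we have $d(\psi_j(x),x)=O(\eps_j)$ uniformly
on each compact set. In particular $\eps_j\neq0$ for large $j$, since otherwise
$\psi_j$ would be the identity on $B_1$, hence on $N$.

In any holomorphic chart the maps $(\psi_j-\id)/\eps_j$ are thus locally
bounded. After extraction they converge in each chart of a countable atlas. A
change of coordinates transforms $\psi_j-\id$ by its differential, up to an
error $O(\eps_j^2)$. The limits therefore define a holomorphic vector field $Z$
on $N$, and $\|Z\|=1$. Formula~\eqref{eq:u} shows that
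$$
2\re\dv Z=\lim_{j\to\infty}u_{\psi_j}/\eps_j\le0 .
$$

\medskip
\noindent{\bf Step 2.} \emph{Rotation of the field.}

Set $f=-\dv Z$. Since $\aut(N)$ is discrete, Lemma~\ref{lem:div}~(c) shows that
$\re f>0$ everywhere. So $\arg f$ takes its values in $(-\pi/2,\pi/2)$. Let
$\theta$ be its supremum, and replace $Z$ by $e^{i(\pi/2-\theta)}Z$. This adds
the non-negative constant $\pi/2-\theta$ to $\arg f$. The new argument takes its
values in $(-\pi/2,\pi/2]$, and its supremum is $\pi/2$. Hence $Z$ is still
dissipative, and there are points $x_j\in N$ such that
\begin{equation}\label{eq:extremal}
\re f(x_j)=o\big(|f(x_j)|\big).
\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{Renormalization by the deck group.}

As $N/\Gamma$ is compact, we may write $x_j=\gamma_j(y_j)$ with
$\gamma_j\in\Gamma$, and assume that $y_j$ converges to a point $y\in N$. The
$\gamma_j$ are isometries, so the fields
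$$
Z_j:=\gamma_j^*Z\,/\,\|\gamma_j^*Z\|
$$
are dissipative, and $f_j:=-\dv Z_j$ is a positive multiple of
$f\circ\gamma_j$. By Corollary~\ref{cor:compact} we may assume that $Z_j$
converges to a non-zero dissipative field $Z_\infty$. The numbers $f_j(y_j)$
converge to $-\dv Z_\infty(y)$, so they are bounded, and~\eqref{eq:extremal}
gives $\re\dv Z_\infty(y)=0$. By Lemma~\ref{lem:div}~(c), $Z_\infty$ generates a
non-trivial one-parameter subgroup of $\aut(N)$. This is the required
contradiction. \qed


\section{The Main Theorem}

We can now show that no deformation of the identity moves the second factor of
the splitting~\eqref{eq:split}.

\begin{thm}\label{thm:precise}
Let $N=D\times R$ be a simply connected divisible manifold, decomposed as
in~\eqref{eq:split}. Then the set
$$
\mathcal F:=\{\psi\in\hol(N)\ :\ \pi\circ\psi=\pi\}
$$
is open and closed in $\hol(N)$.
\end{thm}

\begin{proof}
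Consider the continuous map
$$
\hol(N)\times D\to\hol(R),\qquad(\psi,z)\mapsto\pi\circ\psi(z,\cdot).
$$
By Theorem~\ref{thm:isolated}, the preimage of $\id_R$ is open and closed. Since
$D$ is connected, this preimage is equal to $\mathcal F\times D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The homotheties of the Harish-Chandra realization show that (a) implies (b) and
(c). Conversely $\mathcal F$ contains the identity, so that under either (b) or
(c) it contains a contracting map $\psi$. Then $\pi=\pi\circ\psi^k$ for all $k$,
and the right hand side converges to a constant. Thus $R$ is a point.
\end{proof}

A star-shaped domain is simply connected and satisfies (c). This proves
Theorem~\ref{thm:B}~(a).


\section{Domains with continuous boundary}

Let $\Om\subset\C^n$ be a bounded domain. A point $p\in\partial\Om$ is a
\emph{peak point} if there is a function $\chi$, continuous on $\overline\Om$
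and holomorphic on $\Om$, such that $\chi(p)=1$ and $|\chi|<1$ on
$\overline\Om\setminus\{p\}$. Any point $p\in\overline\Om$ of maximal norm is a
peak point, as one sees by taking $\chi(z)=\exp(\sum z_k\bar p_k-|p|^2)$.

\begin{lem}\label{lem:peak}
Let $p$ be a peak point and let $g_j\in\hol(\Om)$. If $g_j(y_j)\to p$ for a
relatively compact sequence $y_j\in\Om$, then $g_j\to p$ locally uniformly.
\end{lem}

\begin{proof}
Let $g:\Om\to\overline\Om$ be the limit of a subsequence. The holomorphic
function $\chi\circ g=\lim\chi\circ g_j$ takes the value $1$. It is constant by
the maximum principle, so $g\equiv p$.
\end{proof}

The following result implies Theorem~\ref{thm:B}~(b).

\begin{thm}\label{thm:C0}
A divisible bounded domain whose boundary is continuous near a peak point is
biholomorphic to a bounded symmetric domain.
\end{thm}

\begin{proof}
Choose real affine coordinates $(\xi,t)\in\R^{2n-1}\times\R$ centered at the
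peak point $p$, a ball $B$ around $0\in\R^{2n-1}$ and $a>0$ such that
$$
\Om\cap\big(B\times(-2a,2a)\big)=\{\xi\in B,\ b(\xi)<t<2a\},
$$
where $b$ is continuous, $b(0)=0$ and $|b|<a$. Let $U=B\times(-a,a)$, and let
$v\in\C^n$ be the direction vector of the $t$-axis. Then $\Om\cap U$ is
contractible, $p+av\in\Om$, and $x+sv\in\Om$ whenever $x\in\Om\cap U$ and
$0\le s\le a$.

Since $\Om/\Gamma$ is compact, Lemma~\ref{lem:peak} provides a sequence
$\gamma_j\in\Gamma$ converging to $p$ locally uniformly. Every compact subset of
$\Om$ thus lies in the contractible open set $\Om_j:=\gamma_j^{-1}(\Om\cap U)$
for $j$ large. In particular $\Om$ is simply connected, and we may identify it
with $D\times R$ as in~\eqref{eq:split}. Assume by contradiction that $R$ is not
a point.

For $0\le s\le a$, define
$$
\Psi_{j,s}:\Om_j\to\Om,\qquad
\Psi_{j,s}(x)=\gamma_j^{-1}\big(\gamma_j(x)+sv\big).
$$
Fix $z_0\in D$ and set $\psi_{j,s}=\pi\circ\Psi_{j,s}(z_0,\cdot)$. These maps
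take their values in $R$, and are defined on any given compact subset of $R$ for
$j$ large. Let $d_R$ be the Kobayashi distance of $R$, which is complete. Pick a
compact set $K\subset R$ with non-empty interior, and let $\ell>0$ be its
diameter. The function
$$
e_j(s):=\max_{y\in K}d_R(\psi_{j,s}(y),y)
$$
is continuous on $[0,a]$, and $e_j(0)=0$.

The maps $\gamma_j+av$ converge locally uniformly to the interior point $p+av$.
Since $\gamma_j^{-1}$ and $\pi$ do not increase Kobayashi distances, the
diameter of $\psi_{j,a}(K)$ tends to $0$. Hence $e_j(a)\ge\ell/3$ for $j$ large.
Given $0<\eps<\ell/3$, we can therefore choose $s_j$ with $e_j(s_j)=\eps$. By
Lemma~\ref{lem:normal}, a subsequence of $\psi_{j,s_j}$ converges to a map
$\psi^\eps\in\hol(R)$ such that
$$
\max_{y\in K}d_R(\psi^\eps(y),y)=\eps .
$$
In particular $\psi^\eps\neq\id$. By Lemma~\ref{lem:normal} again and the
identity theorem, $\psi^\eps\to\id$ in $\hol(R)$ as $\eps\to0$. This contradicts
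Theorem~\ref{thm:isolated}.
\end{proof}


\section{Domains with \texorpdfstring{$C^1$}{C1} boundary}

A bounded symmetric domain of rank one is a ball. In view of
Theorem~\ref{thm:C0}, part (c) of Theorem~\ref{thm:B} is a consequence of the
next statement.

\begin{thm}\label{thm:C1}
Let $\Om$ be a bounded domain biholomorphic to a bounded symmetric domain. If
$\partial\Om$ is of class $C^1$ near a peak point $p$, then $\Om$ has rank one.
\end{thm}

We keep these hypotheses throughout the section, and use the notation of
Section~\ref{sec:green} for the K\"ahler--Einstein metric of $\Om$. Let
$\delta$ be the Euclidean distance to $\partial\Om$, and $\nu\in\C^n$ the inward
unit normal at $p$. We set
$$
Z=\sum_k\nu_k\partial_k,\qquad f=-\dv Z .
$$

\subsection{The normal field}

Near $p$, the field $iZ$ is almost a Killing field in the following sense.

\begin{lem}\label{lem:blowup}
Let $g_j\in\aut(\Om)$ be such that $g_j(o)\to p$. After extraction, there are
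$c_j>0$ such that $c_j\,g_j^*Z$ converges locally uniformly to a holomorphic
vector field $Y$ for which $H:=-\dv Y$ is real and positive.
\end{lem}

\begin{proof}
In this proof the lengths of vectors are Euclidean. Write $Z_j=g_j^*Z$. Its
complex flow is $\Phi_j^\tau=g_j^{-1}\circ(g_j+\tau\nu)$. If $\re\lambda>0$,
then $\lambda\nu$ points strictly into $\Om$ at all boundary points near $p$.
Moreover $g_j\to p$ locally uniformly by Lemma~\ref{lem:peak}. So there is
$t_\lambda>0$ such that, on any given compact set and for $j$ large, the maps
$\Phi_j^{t\lambda}$ with $0\le t\le t_\lambda$ are defined and take their values
in $\Om$.

Fix a closed Euclidean ball $B\subset\Om$ centered at $o$, and define $c_j$ by
$\max_B|c_jZ_j|=1$. We have $c_j\to0$. Otherwise there would be a fixed $t>0$
such that $\Phi_j^t(o)\in B$ along a subsequence. The points
$g_j(\Phi_j^t(o))=g_j(o)+t\nu$ would then tend both to $p$ and to $p+t\nu$.

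We claim that $c_jZ_j$ is bounded on every compact set $K\subset\Om$. If not,
then $c_j':=1/\max_K|Z_j|$ is $o(c_j)$ along a subsequence. The maps
$\Phi_j^{sc'_j}$ then converge to the identity near $o$, uniformly for
$s\in[0,1]$. As $\Om$ is bounded, Montel's theorem and the identity theorem show
that this convergence holds in the $C^1$ topology on all compact subsets of
$\Om$. But the invariance of $Z_j$ under its own flow gives
$$
\Phi_j^{c'_j}(x)-x=\Big(\int_0^1D\Phi_j^{sc'_j}(x)\,ds\Big)\,c'_jZ_j(x).
$$
Hence $c'_jZ_j\to0$ uniformly on $K$, against the definition of $c'_j$.

We may thus assume that $c_jZ_j$ converges to a field $Y$, which is non-zero on
$B$. Fix $\lambda$ with $\re\lambda>0$ and a relatively compact open set
$\Om'\ni o$. For small $t>0$, the maps $\Phi_j^{t\lambda c_j}$ converge on
$\Om'$ to the time $t$ map of the flow of $\lambda Y$. By
Lemma~\ref{lem:normal} this map is the restriction of an element of
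$\hol(\Om)$. Theorem~\ref{thm:schwarz} and~\eqref{eq:flow} now give
$\re(\lambda\dv Y)\le0$ on $\Om'$. As $\lambda$ and $\Om'$ are arbitrary, $H$ is
real and non-negative. It is not identically zero by Lemma~\ref{lem:div}~(a),
so it is positive by Lemma~\ref{lem:div}~(c).
\end{proof}

From now on, lengths and covariant derivatives refer to $\om$.

\begin{lem}\label{lem:estimates}
There are a neighborhood $U_0$ of $p$ and a constant $C>0$ such that the
following holds on $\Om\cap U_0$.
\begin{enumerate}
\item The function $f$ does not vanish, $|Z|\le C|f|$, and the first two
covariant derivatives of $\log f$ are bounded by $C$. Moreover
$|\nabla\arg f|(x)\to0$ as $x\to p$.
\item We have $\delta|f|\ge1/C$ and $d(o,\cdot)\le C\log(1/\delta)$.
\item For all $k,l$, we have $|\partial_k\wedge\partial_l|=o(\delta^{-2})$ as
$\delta\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Om$ is homogeneous, any sequence tending to $p$ can be written as
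$g_j(o)$ with $g_j\in\aut(\Om)$. By Lemma~\ref{lem:blowup}, a subsequence of
$c_j\,f\circ g_j$ converges with all its derivatives to a positive function,
while $c_j\,g_j^*Z$ converges. This proves (a).

For $x\in\Om$ close to $p$, the half-line $t\mapsto x-t\nu$ first meets
$\partial\Om$ at a time $\tau\le2\delta(x)$, and it stays until then in the
region where (a) holds. By (a), the derivative of $1/|f|$ along this segment is
bounded. The segment has infinite length because $\om$ is complete, so that
$|Z|$, and hence $|f|$, is unbounded on it. It follows that
$1/|f(x)|=O(\delta(x))$.

By homogeneity $\om$ is comparable to the Kobayashi metric. So if $e$ is a
Euclidean unit vector and the disk $\{x+\zeta e:|\zeta|<r\}$ lies in $\Om$, then
\begin{equation}\label{eq:disk}
|e|_x=O(1/r).
\end{equation}
For some fixed $t_0>0$ and all $x\in\Om$ close to $p$, we have
$\delta(x+t\nu)\ge(\delta(x)+t)/2$ for $0\le t\le t_0$. Integrating
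\eqref{eq:disk} along this segment gives the second inequality in (b).

Finally let $q\in\partial\Om$ be a point nearest to $x$. Choose a basis of
$\C^n$, orthonormal for the Euclidean metric, made of the normal at $q$ and of
$n-1$ vectors in the complex tangent space at $q$. The normal has length
$O(1/\delta)$ at $x$. The normal direction is uniformly continuous near $p$, so
for the other vectors one can take $r$ in~\eqref{eq:disk} with
$r/\delta\to\infty$ as $\delta\to0$. They thus have length $o(1/\delta)$, and
(c) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C1}}

Suppose that the rank of $\Om$ is at least $2$. By the polydisk
theorem~\cite[Chapter~5]{Mok89}, there is a proper, totally geodesic,
holomorphic embedding $\iota_0:\D^2\to\Om$ such that every element of
$\aut(\D)\times\aut(\D)$ extends to an automorphism of $\Om$. We may assume
$\iota_0(0)=o$. The induced metric is $\sum a_k|dz_k|^2/(1-|z_k|^2)^2$ for some
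$a_1,a_2>0$.

For $g\in\aut(\Om)$, put $\iota=g\circ\iota_0$ and $\sigma(z)=\iota(z,z)$. We
call such a map $\sigma:\D\to\Om$ a \emph{diagonal disk}. It is proper and
totally geodesic. The orthogonal projection from $\iota^*T\Om$ to $T\D^2$ is
parallel, hence holomorphic. Its two components restrict to holomorphic
sections $\alpha_1,\alpha_2$ of $\sigma^*T^*\Om$, which are linearly independent
at every point and satisfy
\begin{equation}\label{eq:alpha}
|\alpha_k|=O(1-|z|).
\end{equation}
Set $\alpha=a_1\alpha_1+a_2\alpha_2$. For any holomorphic vector field $X$ on
$\Om$, Lemma~\ref{lem:div}~(a) gives
\begin{equation}\label{eq:dbar}
(1-|z|^2)^2\,\partial_{\bar z}\big((\dv X)\circ\sigma\big)
=(1-|z|^2)^2\langle X,\sigma'\rangle=\alpha(X),
\end{equation}
and the right hand side is holomorphic on $\D$.

For $\zeta\in\partial\D$ we consider the geodesic
$c(t)=\sigma(\zeta\tanh(t/2))$, whose speed does not depend on $\sigma$ or
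$\zeta$. Whenever $c(t)\in U_0$, we set
$$
\varphi(t):=\frac{d}{dt}\log|f(c(t))| .
$$
The plan is to bound $\varphi$ from below, hence also $\alpha(Z)$, and to
compare this bound with Lemma~\ref{lem:estimates}~(c).

\medskip
\noindent{\bf Step 1.} \emph{For every $\eps>0$ there is a neighborhood
$U\subset U_0$ of $p$ such that, for all $\sigma$ and $\zeta$,}
\begin{equation}\label{eq:riccati}
\varphi'(t)\ge|\varphi(t)|-\varphi(t)^2-\eps\quad\text{whenever }c(t)\in U .
\end{equation}

Let $\sigma_0$ be the diagonal disk given by $g=\id$, and
$c_0(t)=\sigma_0(\tanh(t/2))$. All the geodesics $c$ and their time translates
are images of $c_0$ under automorphisms of $\Om$. Arguing by contradiction and
using Lemma~\ref{lem:blowup}, it is thus enough to prove the inequality with
$\eps=0$ and with $f\circ c$ replaced by $h=H\circ c_0$, where $H=-\dv Y$ is
real and positive.

By~\eqref{eq:dbar}, the real function $H\circ\sigma_0$ has a holomorphic
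gradient for the Poincar\'e metric. Its Hamiltonian vector field is then
holomorphic and area-preserving, hence Killing. So $H\circ\sigma_0$ is a linear
combination of
$$
1,\qquad\frac{1+|z|^2}{1-|z|^2},\qquad\frac{\re z}{1-|z|^2},\qquad
\frac{\im z}{1-|z|^2}.
$$
It follows that $h(t)=b_0+b_+e^t+b_-e^{-t}$. Since $h>0$ on $\R$ we have
$b_\pm\ge0$, whence $h''\ge|h'|$. This gives
$(h'/h)'\ge|h'/h|-(h'/h)^2$, as required.

\medskip
\noindent{\bf Step 2.} \emph{There are a diagonal disk $\sigma$ and a set
$E\subset\partial\D$ of positive measure with the following property. For each
$\zeta\in E$ there is a Stolz angle at $\zeta$ in which, for $z$ close to
$\zeta$, we have $\sigma(z)\in U_0$ and}
\begin{equation}\label{eq:lower}
|\alpha(Z)(z)|\ge c_1\,\frac{1-|z|}{\delta(\sigma(z))}
\quad\text{for some constant }c_1>0 .
\end{equation}

Geodesics of $\Om$ are minimizing. By Lemma~\ref{lem:estimates}~(b), there is
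therefore $\kappa\in(0,1/2)$, independent of $\sigma$ and $\zeta$, such that
\begin{equation}\label{eq:growth}
\liminf_{t\to+\infty}\frac1t\log|f(c(t))|\ge2\kappa
\end{equation}
whenever $c(t)\in U_0$ for all large $t$. Take an open set $U$ as in Step~1 with
$\eps=\kappa/4$. By Lemma~\ref{lem:estimates}~(a) we may shrink it so that, for
every diagonal disk,
\begin{equation}\label{eq:arg}
(1-|z|^2)\,|\partial_{\bar z}\arg(f\circ\sigma)|\le\kappa/2
\quad\text{whenever }\sigma(z)\in U .
\end{equation}

Let $\chi$ be a peak function at $p$. By homogeneity we can choose $\sigma$ such
that $|\chi(\sigma(0))|>\sup_{\overline\Om\setminus U}|\chi|$. The bounded map
$\sigma$ has angular limits almost everywhere. By the maximum principle for
$\chi\circ\sigma$, the set $E$ of points at which this limit exists and lies in
$U$ has positive measure.

Fix $\zeta\in E$, so that $c(t)\in U$ for all large $t$. By~\eqref{eq:growth} we
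have $\varphi(t)>\kappa$ for some arbitrarily large values of $t$.
By~\eqref{eq:riccati} we have $\varphi'(t)\ge\kappa/4>0$ at any large time for
which $\varphi(t)=\kappa$. Hence $\varphi(t)\ge\kappa$ for all large $t$.

At the point $z=\zeta\tanh(t/2)$ we have
$\varphi(t)\le(1-|z|^2)\,\big|\partial_{\bar z}\log|f\circ\sigma|\big|$.
Together with~\eqref{eq:arg}, this shows that the function
$$
Q(z):=(1-|z|^2)\,|\partial_{\bar z}\log(f\circ\sigma)|
$$
is at least $\kappa/2$ on the radius ending at $\zeta$, near $\zeta$. On
$\sigma^{-1}(U_0)$ the function $Q$ has bounded derivative for the Poincar\'e
metric, because the Hessian of $\log f$ is bounded and $\sigma$ is totally
geodesic. So $Q\ge\kappa/4$ near $\zeta$ on a hyperbolic neighborhood of fixed
width of this radius, hence in a Stolz angle. Finally~\eqref{eq:dbar} reads
$|\alpha(Z)|=(1-|z|^2)\,|f\circ\sigma|\,Q$, and~\eqref{eq:lower} follows from
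Lemma~\ref{lem:estimates}~(b).

\medskip
\noindent{\bf Step 3.} \emph{Conclusion.}

For $1\le k<l\le n$, consider the meromorphic function on $\D$
$$
m_{kl}:=\frac{(\alpha_1\wedge\alpha_2)(\partial_k,\partial_l)}{\alpha(Z)^2}.
$$
As $\sigma$ is proper, $\delta(\sigma(z))\to0$ when $|z|\to1$.
By~\eqref{eq:alpha} and Lemma~\ref{lem:estimates}~(c), the numerator is
$o\big((1-|z|)^2\delta^{-2}\big)$ in each of the Stolz angles of Step~2. In view
of~\eqref{eq:lower}, $m_{kl}$ tends to $0$ in one Stolz angle at every point of
$E$.

We now use two classical theorems on a meromorphic function in the disk,
see~\cite[Chapter~8]{CL66}. By Plessner's theorem, at almost every boundary
point either the function has an angular limit, or its cluster set in every
Stolz angle is the whole sphere. So $m_{kl}$ has angular limit $0$ almost
everywhere on $E$. By the Lusin--Privalov theorem, a function with angular limit
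$0$ on a set of positive measure vanishes identically. Hence $m_{kl}\equiv0$ for
all $k,l$, that is, $\alpha_1\wedge\alpha_2\equiv0$. This is absurd, since
$\alpha_1$ and $\alpha_2$ are linearly independent. \qed

\begin{rmk}\label{rmk:teich}
The proof of Lemma~\ref{lem:blowup} applies to any complete hyperbolic bounded
domain that carries a complete K\"ahler--Einstein metric and has $C^1$ boundary
near a peak point $p$. The field $iY$ then generates a one-parameter group of
automorphisms, by Lemma~\ref{lem:div}~(c).

It follows that the Teichm\"uller space of closed surfaces of genus at least $2$
is not biholomorphic to a bounded domain with $C^1$ boundary. Indeed, this space
is complete hyperbolic with discrete automorphism group~\cite{Roy71}, and it
carries a complete K\"ahler--Einstein metric~\cite{MY83}. Let $\chi$ be a peak
function at $p$. The supremum of $|\chi\circ\gamma|$ over all $\gamma$ in the
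mapping class group is a bounded continuous plurisubharmonic function. It
descends to the moduli space, which has a smooth quasi-projective finite cover,
so it is constant, and its value must be $1$. Thus the orbit of $o$ accumulates
at $p$, and the lemma contradicts the discreteness of the automorphism group.
\end{rmk}


\begin{thebibliography}{Zim21b}

\bibitem[Aub78]{Aub78}
T.~Aubin.
\newblock \'Equations du type Monge--Amp\`ere sur les vari\'et\'es
k\"ahl\'eriennes compactes.
\newblock {\em Bull. Sci. Math.}, 102:63--95, 1978.

\bibitem[BP91]{BP91}
E.~Bedford and S.~Pinchuk.
\newblock Domains in $\C^{n+1}$ with noncompact automorphism group.
\newblock {\em J. Geom. Anal.}, 1:165--191, 1991.

\bibitem[CL21]{CL21}
Y.-J. Choi and K.-H. Lee.
\newblock Existence of a complete holomorphic vector field via the
K\"ahler--Einstein metric.
\newblock {\em Ann. Global Anal. Geom.}, 60:97--109, 2021.

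\bibitem[CL66]{CL66}
E.~F. Collingwood and A.~J. Lohwater.
\newblock {\em The theory of cluster sets}.
\newblock Cambridge University Press, 1966.

\bibitem[FR14]{FR14}
C.~Favre and M.~Ruggiero.
\newblock Normal surface singularities admitting contracting automorphisms.
\newblock {\em Ann. Fac. Sci. Toulouse Math. (6)}, 23:797--828, 2014.

\bibitem[Fra89]{Fra89}
S.~Frankel.
\newblock Complex geometry of convex domains that cover varieties.
\newblock {\em Acta Math.}, 163:109--149, 1989.

\bibitem[Fra95]{Fra95}
S.~Frankel.
\newblock Locally symmetric and rigid factors for complex manifolds via harmonic
maps.
\newblock {\em Ann. of Math. (2)}, 141:285--300, 1995.

\bibitem[GT01]{GT01}
D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Springer, 2001.

\bibitem[Gri71]{Gri71}
P.~A. Griffiths.
\newblock Complex-analytic properties of certain Zariski open sets on algebraic
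varieties.
\newblock {\em Ann. of Math. (2)}, 94:21--51, 1971.

\bibitem[Kob98]{Kob98}
S.~Kobayashi.
\newblock {\em Hyperbolic complex spaces}.
\newblock Springer, 1998.

\bibitem[Mat57]{Mat57}
Y.~Matsushima.
\newblock Sur la structure du groupe d'hom\'eomorphismes analytiques d'une
certaine vari\'et\'e k\"ahl\'erienne.
\newblock {\em Nagoya Math. J.}, 11:145--150, 1957.

\bibitem[Mok89]{Mok89}
N.~Mok.
\newblock {\em Metric rigidity theorems on Hermitian locally symmetric
manifolds}.
\newblock World Scientific, 1989.

\bibitem[MY83]{MY83}
N.~Mok and S.-T. Yau.
\newblock Completeness of the K\"ahler--Einstein metric on bounded domains and
the characterization of domains of holomorphy by curvature conditions.
\newblock {\em Proc. Sympos. Pure Math.}, 39, Part~1:41--59, 1983.

\bibitem[Mor24]{Mor24}
K.~Morvan.
\newblock Singularities admitting contracting automorphisms.
\newblock arXiv:2412.11583, 2024.

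\bibitem[Nad90]{Nad90}
A.~M. Nadel.
\newblock Semisimplicity of the group of biholomorphisms of the universal
covering of a compact complex manifold with ample canonical bundle.
\newblock {\em Ann. of Math. (2)}, 132:193--211, 1990.

\bibitem[Nar71]{Nar71}
R.~Narasimhan.
\newblock {\em Several complex variables}.
\newblock University of Chicago Press, 1971.

\bibitem[PW26]{PW26}
X.~Pu and L.~Wang.
\newblock Finite volume quotients of bounded domains with piecewise smooth
boundary.
\newblock arXiv:2610.19807, 2026.

\bibitem[Ros79]{Ros79}
J.-P. Rosay.
\newblock Sur une caract\'erisation de la boule parmi les domaines de $\C^n$ par
son groupe d'automorphismes.
\newblock {\em Ann. Inst. Fourier}, 29(4):91--97, 1979.

\bibitem[Roy71]{Roy71}
H.~L. Royden.
\newblock Automorphisms and isometries of Teichm\"uller space.
\newblock In {\em Advances in the theory of Riemann surfaces}, Ann. of Math.
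Studies 66, pages 369--383. Princeton University Press, 1971.

\bibitem[Sha77]{Sha77}
G.~B. Shabat.
\newblock The complex structure of domains covering algebraic surfaces.
\newblock {\em Funct. Anal. Appl.}, 11:135--142, 1977.

\bibitem[Vey70]{Vey70}
J.~Vey.
\newblock Sur la division des domaines de Siegel.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 3:479--506, 1970.

\bibitem[Won77]{Won77}
B.~Wong.
\newblock Characterization of the unit ball in $\C^n$ by its automorphism group.
\newblock {\em Invent. Math.}, 41:253--257, 1977.

\bibitem[Yau78a]{Yau78a}
S.-T. Yau.
\newblock On the Ricci curvature of a compact K\"ahler manifold and the complex
Monge--Amp\`ere equation, I.
\newblock {\em Comm. Pure Appl. Math.}, 31:339--411, 1978.

\bibitem[Yau78b]{Yau78b}
S.-T. Yau.
\newblock A general Schwarz lemma for K\"ahler manifolds.
\newblock {\em Amer. J. Math.}, 100:197--203, 1978.

\bibitem[Zim21a]{Zim21a}
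A.~Zimmer.
\newblock Smoothly bounded domains covering compact manifolds.
\newblock {\em Indiana Univ. Math. J.}, 70:2653--2676, 2021.

\bibitem[Zim21b]{Zim21b}
A.~Zimmer.
\newblock Smoothly bounded domains covering finite volume manifolds.
\newblock {\em J. Differential Geom.}, 119:161--182, 2021.

\end{thebibliography}

\end{document}
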